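\documentclass[12pt, reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Large class groups and many rational periodic points]{Number fields of any signature with large class groups, and polynomials with many rational periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

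\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, for any large degree $d$, any signature $(r_1,r_2)$ and any $n\geq 2$, there are infinitely many number fields of that degree and signature whose class group has $n$-rank at least $r_2+d^c$. This improves Nakano's bound $r_2+1$ by a power of the degree, uniformly in $n$. We also construct polynomials of degree $d$ over $\Q$ with at least $d+d^c$ rational periodic points, whereas Doyle and Hyde asked if the number of rational preperiodic points is always $d+O(\log d)$. Both results follow from an interpolation theorem: a polynomial of degree $d$ with $d$ distinct rational roots can take arbitrary non-zero values on a suitable set of $d^c$ rational numbers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $L$ be a number field of degree $d=r_1+2r_2$, with $r_1$ real and $r_2$ complex places. Its ideal class group $\Cl(L)$ is a finite abelian group. For $n\geq 2$, the largest $r$ such that $\Cl(L)$ has a subgroup isomorphic to $(\Z/n\Z)^r$ is called the $n$-rank of $\Cl(L)$.

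A folklore conjecture predicts that the $n$-rank is unbounded among the fields of any fixed degree $d\geq 2$. For general $d$ and $n$, much less is known. In 1985, Nakano \cite{Nakano} proved that each signature contains infinitely many fields of $n$-rank at least $r_2+1$, and the survey \cite{GL} records this as the best bound for general $d$ and $n$. Our first main result replaces the term $1$ by a power of the degree.

\begin{theorem}\label{thm:class}
There are absolute constants $c>0$ and $d_0$ such that the following holds. Let $d=r_1+2r_2\geq d_0$ and $n\geq 2$. There are infinitely many number fields $L$ of signature $(r_1,r_2)$ such that the $n$-rank of $\Cl(L)$ is at least $r_2+d^c$.
\end{theorem}

There is a similar barrier in arithmetic dynamics. Lagrange interpolation gives polynomials of degree $d$ over $\Q$ with $d+1$ preperiodic points in $\Q$, and it is difficult to find many more. Doyle and Hyde \cite{DH} found polynomials of degree at most $d$ with $d+\lfloor\log_2 d\rfloor$ such points for all large $d$. They asked for the order of growth of the maximum, and in particular whether it is $d+O(\log d)$. Our second main result shows that the excess over $d$ is at least a power of $d$, even if we count only periodic points.

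\begin{theorem}\label{thm:periodic}
There are absolute constants $c>0$ and $d_0$ such that for any $d\geq d_0$ there is a monic polynomial in $\Q[x]$ of degree $d$ with $d$ fixed points in $\Q$ and a cycle of length at least $d^c$ in $\Q$.
\end{theorem}

Both theorems are consequences of the following statement.

\begin{theorem}\label{thm:interpolation}
There is an absolute constant $C$ such that for any $k\geq 2$ there is a set $A$ of $k$ rational numbers with the following property. For any $d\geq k^C$ and any function $\lambda\colon A\to\Q^\times$, there is a monic polynomial $f\in\Q[x]$ of degree $d$, with $d$ distinct rational roots, such that $f(a)=\lambda(a)$ for all $a\in A$. Moreover, we can arrange that $f$ has $d-1$ distinct critical values and no critical point in $A$.
\end{theorem}

\subsection{Motivation}\label{subsec:motivation}
The construction of class groups with a given subgroup goes back to Nagell \cite{Nagell}, who found infinitely many imaginary quadratic fields of $n$-rank at least $1$. Yamamoto \cite{Yamamoto} obtained $n$-rank $2$ for imaginary and $n$-rank $1$ for real quadratic fields. In arbitrary degree, Azuhata and Ichimura \cite{AI} obtained $r_2$, shortly before the work of Nakano.

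More recently, the problem has been studied by specialising torsion on Jacobians of curves, see \cite{GL}. In this way, Levin \cite{Levin} obtained fields of degree $d$ and $n$-rank at least
$$\left\lfloor\frac{d+1}{2}\right\rfloor+\frac{d}{n-1}-n,$$
which improves on Nakano's bound when $d\geq n^2$. J.~Gillibert and P.~Gillibert \cite{GG} obtained $n$-rank $d-1$ when $n$ is coprime to $6$ and $d$ is the order of a finite subgroup of $\mathrm{PGL}_2(\Q)$. The first result needs $n$ to be small compared to $d$, and the second one concerns $d\leq 12$. In Theorem~\ref{thm:class}, there is no relation between $n$ and $d$, and totally real fields are included.

On the dynamical side, Morton and Silverman \cite{MS} conjectured that the number of rational preperiodic points of a map of degree $d\geq 2$ over $\Q$ is bounded in terms of $d$. Theorem~\ref{thm:periodic} limits the shape of such a bound for polynomials. For large $d$, it also confirms the prediction of Hutz \cite{Hutz} that some polynomial of degree $d$ has at least $d+\max(6,\lfloor\log_2 d\rfloor)$ rational periodic points.

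\subsection{Our strategy}\label{subsec:strategy}
Given Theorem~\ref{thm:interpolation}, we take a polynomial $f$ with $d$ rational points in one fibre and $k$ in another. Our number fields are residue fields of points on the \emph{fibre product} of the maps $x\mapsto f(x)/(f(x)-1)$ and $t\mapsto t^n$. This step follows the method of Yamamoto and Nakano, in the geometric form explained in \cite{GL}.

To construct $f$, we \emph{glue} many copies of a projective line with $k$ marked points inside $\PP^2$, in such a way that each point of the plane occurs equally often as the first, the second, \dots, the $k$-th marked point. A general line of $\PP^2$ meets each copy once, and the intersection points are the roots of a polynomial. As this line moves, all the roots move, but the ratios of the values at the marked points do not. A configuration with one prescribed defect lets us change one value independently of the others.

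The main work is to find such configurations with only $k^{O(1)}$ lines. We first solve the problem with real weights, and then round the weights to $0$ or $1$, starting from the lines of the largest height. Here we use three ideas from combinatorics: the pigeonhole construction of small switching components in discrete tomography \cite{AL}, the rounding argument of Beck and Fiala \cite{BF}, and the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, applied in stages as in \cite{GKLO}. We prove the versions that we need.

\medskip
\noindent\textbf{Points near a circle.} Our lines are given by integer matrices $\gamma$, and the marked points by vectors $a_1,\ldots,a_k\in\Z^2$. If we asked for the multiset of \emph{vectors} $\gamma a_i$ to be independent of $i$, then a comparison of second moments would put all the $a_i$ on one conic. This is very restrictive, as a circle of radius $R$ has only $R^{o(1)}$ lattice points. Instead, we take the $a_i$ only close to a circle, and we compensate by using that $x$ and $qx$ define the same point of $\PP^2$. This is the step which gives a power of $d$.

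\medskip
\noindent\textbf{Notation.} We write $|\cdot|$ for the Euclidean norm on $\R^2=\C$ and for the maximum norm on $\R^3$. The point of $\PP^2(\Q)$ defined by $x\in\Q^3\setminus\{0\}$ is $[x]$. Its height is $|x|$ when $x\in\Z^3$ is primitive. The standard basis of $\Z^3$ is $e_1,e_2,e_3$, and $\one$ denotes an indicator function. All implied constants are absolute.

\subsection{Outline of the article}\label{subsec:outline}
In Section~\ref{sec:split}, we state the result on configurations of lines and deduce everything else from it.
\begin{itemize}
\item In \S\ref{subsec:interpolation}, we prove Theorem~\ref{thm:interpolation}.
\item In \S\ref{subsec:periodic} and \S\ref{subsec:class}, we prove Theorems~\ref{thm:periodic} and~\ref{thm:class}.
\end{itemize}
In Section~\ref{sec:lines}, we construct the configurations.
\begin{itemize}
\item In \S\ref{subsec:marked} and \S\ref{subsec:weights}, we choose the marked points and introduce two basic kinds of weights.
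\item In \S\ref{subsec:positive} and \S\ref{subsec:correct}, we solve the problem over $\R$.
\item In \S\ref{subsec:rounding}, we round the real solution.
\end{itemize}
We finish with a question in Section~\ref{sec:question}.

\section{Split polynomials}\label{sec:split}

An integer $3\times 2$ matrix $\gamma$ of rank two parametrises a line in $\PP^2$. By a \emph{cycle}\footnote{In \S\ref{subsec:periodic}, this word has its dynamical meaning.} we mean a finite formal combination of points of $\PP^2(\Q)$, with integer or real coefficients. Its degree is the sum of the coefficients. We prove the following theorem in Section~\ref{sec:lines}.

\begin{theorem}\label{thm:lines}
For any sufficiently large $k$, there are pairwise non-proportional vectors $a_1,\ldots,a_k\in\Z^2$ with the following property. For each $1\leq i\leq k$, there are a cycle $T_i$ and a set $\Gamma_i$ of at most $k^{O(1)}$ pairwise non-proportional integer $3\times2$ matrices of rank two such that
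$$\sum_{\gamma\in\Gamma_i}[\gamma a_j]=\begin{cases}T_i+[e_1]-[e_2]&\text{if } j=i,\\ T_i&\text{if } j\neq i.\end{cases}$$
\end{theorem}

\subsection{Interpolation}\label{subsec:interpolation}

\begin{proof}[Proof of Theorem~\ref{thm:interpolation}]
We may pass to a subset of $A$ and increase $C$, so it is enough to construct a set $A$ of $k-1$ elements for each large $k$. Take the data from Theorem~\ref{thm:lines}. After a rational change of coordinates in $\Q^2$ and a rescaling of the vectors and matrices, we may assume that $a_k=(1,0)$ and $a_j=(\alpha_j,1)$ for $j<k$. Let $A=\{\alpha_1,\ldots,\alpha_{k-1}\}$. Put $\lambda_j=\lambda(\alpha_j)$ for $j<k$, and $\lambda_k=1$.

For a row vector $z=(z_1,z_2,z_3)$ of variables, consider the binary form $F_{i,z}(v)=\prod_{\gamma\in\Gamma_i}z\gamma v$. Up to a constant factor, the linear form $z\mapsto z\gamma a_j$ depends only on $[\gamma a_j]$. Hence, there are a non-zero polynomial $\Phi_i(z)$ and constants $\kappa_{ij}\in\Q^\times$ such that
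$$F_{i,z}(a_i)=\kappa_{ii}\Phi_i(z)\frac{z_1}{z_2},\qquad F_{i,z}(a_j)=\kappa_{ij}\Phi_i(z)\quad\text{for } j\neq i.$$
If $C$ is large enough, then $M=d-3\sum_i\#\Gamma_i$ is greater than $k$. Take variables $b_1,\ldots,b_M$, and vectors of variables $z^{i,s}$ for $1\leq i\leq k$ and $1\leq s\leq 3$. Define
$$F_0(X,Y)=\prod_{l=1}^M(X-b_lY),\qquad F=F_0\cdot\prod_{i=1}^k\prod_{s=1}^3\frac{F_{i,z^{i,s}}}{\Phi_i(z^{i,s})}.$$
This is a product of $d$ linear forms, and the condition $F(a_j)=\lambda_j$ reads
\begin{equation}\label{eq:values}
F_0(a_j)\cdot\prod_{i=1}^k\kappa_{ij}^3\cdot\prod_{s=1}^3\frac{z_1^{j,s}}{z_2^{j,s}}=\lambda_j.
\end{equation}
For each $j$, we solve \eqref{eq:values} for $z_1^{j,3}$, and regard all the other variables as free parameters. Then $f(x)=F(x,1)$ is monic of degree $d$, it takes the required values on $A$, and its roots are rational functions of the parameters.

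These rational functions are distinct. Indeed, the $b_l$ and the coordinates of any two of the vectors $z^{i,s}$ are still algebraically independent, and the root of $v\mapsto z\gamma v$ is a non-constant function of $z$ because $\gamma$ has rank two. So we only need to compare the factors coming from the same $z$ and from $\gamma,\gamma'\in\Gamma_i$. Write $z\gamma=(\ell_1,\ell_2)$ and $z\gamma'=(\ell_1',\ell_2')$. The linear forms $\ell_1,\ell_2$ are independent, so $\ell_1\ell_2'=\ell_2\ell_1'$ implies that $\gamma$ and $\gamma'$ are proportional, i.e., equal.

Each of the remaining requirements on $f$ is a Zariski open condition on the parameters. Since rational points are dense in affine space, it is enough to satisfy them with real parameters. Start with real parameters for which the roots of $f$ are distinct, and write $f=f_0f_1$, where $f_0=F_0(x,1)$. Let $P=\prod_{a\in A}(x-a)$. We may replace $f_0$ by $f_0+Pg$, where $g\in\R[x]$ is small and of degree at most one. The new polynomial is monic of degree $M$, has real roots, and has the same values on $A$, so \eqref{eq:values} holds with the same $z^{i,s}$.

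This replacement changes $f'(a)$ by $g(a)P'(a)f_1(a)$, so we may first arrange that $f'(a)\neq0$ for all $a\in A$. The $d-1$ critical points of $f$ are real and simple, so the critical values are analytic functions of $g$. The value at a critical point $\rho$ has differential $g\mapsto g(\rho)P(\rho)f_1(\rho)$, and $P(\rho)f_1(\rho)\neq0$. These differentials are pairwise distinct. Hence, the critical values are pairwise distinct for a general small $g$.
\end{proof}

\subsection{Rational periodic points}\label{subsec:periodic}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Let $k=\lfloor d^{1/C}\rfloor\geq2$, let $A$ be as in Theorem~\ref{thm:interpolation}, and let $\sigma$ be a cyclic permutation of $A$. Take $f$ with $f(a)=\sigma(a)-a$ for $a\in A$. The polynomial $x+f(x)$ fixes the $d$ roots of $f$ and acts on $A$ as $\sigma$. Thus, any $c<1/C$ works for large $d$.
\end{proof}

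\begin{remark}
In the same way, any map $A\to A$ without fixed points is induced by a monic polynomial of degree $d$ with $d$ rational fixed points.
\end{remark}

\subsection{Fibre products and class groups}\label{subsec:class}

We use Hilbert's irreducibility theorem in the following standard form, see \cite[Chapter~3]{Serre}. Let $K$ be a number field and $S$ a finite set of primes. Given finitely many covers of $\PP^1_K$ by irreducible curves, the set of $t\in\Q$ over which all the fibres are irreducible over $K$ is dense in $\R\times\prod_{p\in S}\Q_p$.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Let $k=\lfloor d^{1/C}\rfloor\geq 2$. We construct fields of $n$-rank at least $r_2+k-2$, which is enough. Apply Theorem~\ref{thm:interpolation} with $\lambda=1$, and let $B$ be the set of roots of $f$. Let $S$ be a finite set of primes such that, for $p\notin S$, the elements of $A\cup B$ are $p$-integral and distinct modulo $p$, and $f'(a)$ is a $p$-adic unit for all $a\in A$. Fix $a_0\in A$ and $b_0\in B$, and put
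$$I=(A\cup B)\setminus\{a_0,b_0\},\qquad u_\beta(x)=\frac{x-\beta}{x-a_0}\quad\text{for }\beta\in I.$$
For a rational number $0<t<1$, let $\tau=t^n/(t^n-1)$, let $\theta$ be a root of $f(x)=\tau$, and let $L=\Q(\theta)$. Note that $\tau/(\tau-1)=t^n$. We impose three conditions on $t$.

\emph{The signature.} The polynomial $f$ has $\lfloor d/2\rfloor$ local minima, with distinct negative values, and its local maxima have positive values. As $t$ goes from $0$ to $1$, the number $\tau$ decreases from $0$ to $-\infty$, so the number of real roots of $f-\tau$ drops from $d$ to $0$ or $1$ in steps of two. We take $t$ in an open interval on which this number is $r_1$.

\emph{The valuations.} For $p\in S$, we take $t$ so close to $1$ in $\Q_p$ that every root of $f-\tau$ has larger $p$-adic absolute value than every element of $A\cup B$. We claim that each $u_\beta(\theta)$ then generates the $n$-th power of a fractional ideal of $L$. Let $v$ be the normalised valuation at a prime of $L$ above $p$. If $p\in S$ or $v(\theta)<0$, then $v(u_\beta(\theta))=0$. Otherwise, all $v(\theta-\beta)$ with $\beta\in A\cup B$ are non-negative, and at most one of them is positive. If this happens for $\beta\in B$, then $v(\theta-\beta)=v(\tau)$ and $v(\tau-1)=0$. If it happens for $\beta\in A$, then $v(\theta-\beta)=v(\tau-1)$ and $v(\tau)=0$. In both cases, $v(\theta-\beta)=\pm nv(t)$, which proves the claim.

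\emph{The independence.} Let $\ell$ be a prime dividing $n$, and let $u=\prod_{\beta\in I}u_\beta^{e_\beta}$, where the exponents $0\leq e_\beta<\ell$ are not all zero. Consider the fibre product over the $x$-line of the curves
$$t^n=\frac{f(x)}{f(x)-1}\qquad\text{and}\qquad y^\ell=u(x).$$
The second cover is geometrically irreducible and unramified above $b_0$, whereas the first one is totally ramified there. So the fibre product is geometrically irreducible, and it has degree $d\ell$ over the $t$-line. Let $K$ be any number field containing the $n$-th roots of unity. By Hilbert's theorem, we can choose $t$ satisfying the previous two conditions such that
\begin{equation}\label{eq:degree}
\big[K\big(\theta,u(\theta)^{1/\ell}\big):K\big]=d\ell\qquad\text{for all such $\ell$ and $u$.}
\end{equation}
In particular, $L$ has degree $d$ and signature $(r_1,r_2)$, and it is linearly disjoint from $K$. By enlarging $K$, we obtain infinitely many different fields.

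The elements $u_\beta(\theta)$ define a homomorphism $(\Z/n\Z)^I\to L^\times/L^{\times n}$. If its kernel had an element of prime order $\ell$, then some $u(\theta)^{n/\ell}$ would be an $n$-th power in $L$. Then $u(\theta)$ would be an $\ell$-th power in $K(\theta)$, contradicting \eqref{eq:degree}. So this homomorphism is injective. Taking $n$-th roots of the principal ideals, we obtain a homomorphism $(\Z/n\Z)^I\to\Cl(L)$ whose kernel embeds in $\Oh_L^\times/\Oh_L^{\times n}$. By Dirichlet's unit theorem, this kernel can be generated by $r_1+r_2$ elements. Hence, the $n$-rank of the image is at least
$$\#I-r_1-r_2=(d+k-2)-r_1-r_2=r_2+k-2.\qedhere$$
\end{proof}

\section{Configurations of lines}\label{sec:lines}

We now prove Theorem~\ref{thm:lines}. Throughout this section, $k$ is sufficiently large, and
$$\delta=k^{-2},\qquad \varepsilon=k^{-52},\qquad R=k^{200},\qquad J=k^2R,\qquad Q=2R^2.$$
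We fix a prime $q$ with $k^{14}\leq q\leq 2k^{14}$, and put $\zeta=\exp(\pi\sqrt{-1}/k)$. For $a\in\R^2=\C$, we write $a^\perp=\sqrt{-1}\,a$.

\subsection{The marked points}\label{subsec:marked}

\begin{lemma}\label{lem:marked}
There are primitive vectors $a_1,\ldots,a_k\in\Z^2$, sets $S_i\subseteq\Z^2\cap[-J,J]^2$, and signs $\epsilon_i\colon S_i\to\{\pm1\}$ such that the following holds for each $i$.
\begin{itemize}
\item[(a)] We have $|a_i-R\zeta^i|\leq\varepsilon R$ and $a_i\equiv(1,i)\pmod q$.
\item[(b)] We have $\langle p,a_i\rangle\neq0$ for all $p\in S_i$.
\item[(c)] For $j\neq i$, we have $\sum_{p\in S_i}\epsilon_i(p)\one_{\langle p,a_j\rangle}=\one_0$ as functions on $\Z$.
\end{itemize}
\end{lemma}

\begin{proof}
The vectors satisfying (a) contain an $L\times L$ square array with step $q$, where $L=\lfloor\varepsilon R/q\rfloor\gg k^{134}$. None of them is divisible by $q$ or by a prime greater than $2R$, and any other prime $\ell$ divides at most $(L/\ell+1)^2$ vectors of the array. Since $\sum_\ell\ell^{-2}<1/2$, at least $L^2/2-O(L\log R+R)\geq k^4$ of them are primitive. These primitive vectors are pairwise non-proportional. We choose $a_i$ among them uniformly at random, independently for each $i$.

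Fix $i$ and the vectors $a_j$ with $j\neq i$. On the square $\{1,\ldots,J\}^2$, the function $\langle\cdot,a_j\rangle$ takes at most $2RJ$ values, each at most $J$ times. For a subset of the square, record how many of its points lie on each level set of each of these $k-1$ functions. There are at most $(J+1)^{2kRJ}<2^{J^2}$ possible records, so two different subsets have the same one. Fix such a pair, depending only on the $a_j$ with $j\neq i$, and let $g$ be the difference of their indicator functions.

The convex hull of the support of $g$ has perimeter at most $4J$. An edge orthogonal to a candidate for $a_i$ has length at least $R/2$, so at most $8k^2$ candidates are orthogonal to an edge. Thus, with probability at least $1-8k^{-2}$, the function $\langle\cdot,a_i\rangle$ attains its maximum on the support of $g$ at a single point. With positive probability, this holds for all $i$ at once. Translate $g$ so that this point is $0$, and change the sign of $g$ if necessary so that $g(0)=-1$. We take for $S_i$ the rest of the support, and for $\epsilon_i$ the restriction of $g$.
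\end{proof}

We fix these data. For $i\neq j$, write
$$a_j=\mu_{ij}a_i+\nu_{ij}a_i^\perp,\qquad \Delta_{ij}=\langle a_i^\perp,a_j\rangle=\det(a_i,a_j)=\nu_{ij}|a_i|^2.$$
By (a), we have $\mu_{ij}+\sqrt{-1}\,\nu_{ij}=\zeta^{j-i}+O(\varepsilon)$ and $\Delta_{ij}\equiv j-i\pmod q$. Therefore,
\begin{equation}\label{eq:geometry}
|\mu_{ij}|\leq1-2\delta,\qquad|\nu_{ij}|\geq 1/k,\qquad R^2/k\leq|\Delta_{ij}|\leq Q,\qquad q\nmid\Delta_{ij}.
\end{equation}
We also note that $|\langle p,a_j\rangle|\leq 2RJ$ for all $p\in S_i$ and all $j$.

\subsection{Weights on matrices}\label{subsec:weights}

\begin{definition}
A \emph{weight} is a finitely supported real function $\xi$ on the set of integer $3\times2$ matrices. For a finitely supported function $r$ on $\Z^3$, we write $[r]$ for the cycle $\sum_{x\neq0}r(x)[x]$. We put
$$X_i\xi(x)=\sum_{\gamma a_i=x}\xi(\gamma),\qquad\partial_i\xi=[X_i\xi].$$
For a cycle $D$ supported on points of height at most $m$, let $\|D\|_m$ be the minimum of $\|r\|_\infty$ over all $r$ supported in $[-m,m]^3$ with $[r]=D$. A bound on $\|D\|_m$ always includes this condition on the support.
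\end{definition}

The norm $\|D\|_m$ is at most the largest absolute value of a coefficient of $D$. If $\xi$ is supported on matrices of rank two, then all the cycles $\partial_i\xi$ have the same degree.

\begin{definition}
A tuple $\mathbf m=(m_1,\ldots,m_k)$ of positive real numbers is \emph{admissible} if $m_j\geq(1-\delta)m_i$ for all $i,j$. For such a tuple, we put
$$m=\min_i m_i,\qquad h=\lfloor\delta m/Q\rfloor,\qquad\Omega(\mathbf m)=\{\gamma\colon|\gamma a_i|\leq m_i\text{ for all } i\}.$$
\end{definition}

In what follows, $m$ is always at least a large fixed power of $k$, so $h\geq\delta m/2Q$. We will use two kinds of weights.

The first kind comes from Lemma~\ref{lem:marked}. For $x,y\in\Z^3\setminus\{0\}$ and $p\in S_i$, let $\gamma_{p,x,y}$ be the matrix of the map $v\mapsto\langle p,v\rangle x+\langle a_i^\perp,v\rangle y$, and put
$$G_i(x,y)=\sum_{p\in S_i}\epsilon_i(p)\one_{\gamma_{p,x,y}}.$$
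This matrix sends $a_i$ to $\langle p,a_i\rangle x$ and $a_j$ to $\langle p,a_j\rangle x+\Delta_{ij}y$. By (c), the signs $\epsilon_i(p)$ add up to $1$. So (b) and (c) give
\begin{equation}\label{eq:gadget}
\partial_iG_i(x,y)=[x],\qquad\partial_jG_i(x,y)=[y]\quad\text{for } j\neq i.
\end{equation}
Note that, for given $i$ and $p$, the matrix $\gamma_{p,x,y}$ determines $x$ and $y$.

The second kind spreads a function along the fibres of $\gamma\mapsto\gamma a_i$. Let $\Lambda(u)=\prod_{l=1}^3\max(0,1-|u_l|)$. For a function $r$ on $\Z^3$ supported in $[-m_i,m_i]^3$, define the weight
$$P_ir(\gamma)=r(\gamma a_i)\,h^{-3}\Lambda\left(\frac{\gamma a_i^\perp}{h|a_i|^2}\right).$$
Since $a_i$ is primitive, the vector $\gamma a_i^\perp/|a_i|^2$ runs once through a translate of $\Z^3$ as $\gamma$ runs through a fibre. The sum of $h^{-3}\Lambda(\cdot/h)$ over any such translate is $1$, so
\begin{equation}\label{eq:own}
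X_iP_ir=r,\qquad\|P_ir\|_\infty\leq h^{-3}\|r\|_\infty.
\end{equation}
For $j\neq i$, we have $\gamma a_j=\mu_{ij}\gamma a_i+\Delta_{ij}\gamma a_i^\perp/|a_i|^2$. On the support of $P_ir$, this gives $|\gamma a_j|\leq(1-2\delta)m_i+Qh\leq m_j$, so $P_ir$ is supported in $\Omega(\mathbf m)$. Moreover, $\gamma\mapsto\gamma a_i$ maps the matrices with $\gamma a_j=x'$ bijectively onto a coset $\mathcal C_{ij}(x')$ of $\Delta_{ij}\Z^3$. Hence,
\begin{equation}\label{eq:cross}
X_jP_ir(x')=h^{-3}\sum_{x\in\mathcal C_{ij}(x')}r(x)\,\Lambda\left(\frac{x'-\mu_{ij}x}{h\Delta_{ij}}\right).
\end{equation}

\subsection{A positive approximate solution}\label{subsec:positive}

\begin{lemma}\label{lem:positive}
Let $H$ be at least a sufficiently large fixed power of $k$, and let $\Omega=\Omega(H,\ldots,H)$. There are a weight $\xi_0$ supported on $\Omega$, with $3/4\leq\xi_0\leq5/4$ on $\Omega$, and a real cycle $T_0$ supported on points of height at most $H$, such that
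$$\|\partial_i\xi_0-T_0\|_H\leq k^{O(1)}H^2\qquad\text{for all } i.$$
\end{lemma}

\begin{proof}
We first compute $X_i\one_\Omega$. For $|s|\leq1$, let $c_i(s)$ be the length of the interval of all $y\in\R$ with $|\mu_{ij}s+\nu_{ij}y|\leq1$ for all $j\neq i$. With $\mu'_{ij}=\mathrm{sgn}(\nu_{ij})\mu_{ij}$, we have
$$c_i(s)=\min_{j\neq i}\frac{1-\mu'_{ij}s}{|\nu_{ij}|}+\min_{j\neq i}\frac{1+\mu'_{ij}s}{|\nu_{ij}|}.$$
For every $i$, the numbers $\mu'_{ij}+\sqrt{-1}\,|\nu_{ij}|$ are $\zeta,\ldots,\zeta^{k-1}$ in some order, up to $O(\varepsilon)$. So $c_i$ is bounded by $O(1)$, has Lipschitz constant $O(k)$, and satisfies $c_i-c_1=O(k^2\varepsilon)$.

The conditions defining $\Omega$ apply to each row of $\gamma$ separately. The number of allowed rows $w$ with a given value $\langle w,a_i\rangle=x_l\in[-H,H]$ is $H|a_i|^{-2}c_i(x_l/H)+O(1)$. Let $U=[-1,1]^3$, and put
$$\beta=(H/R^2)^3,\qquad\varphi_i(u)=(R/|a_i|)^6\,c_i(u_1)c_i(u_2)c_i(u_3)\quad\text{for } u\in U.$$
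We extend all functions on $U$ by zero. Then
\begin{equation}\label{eq:xray}
X_i\one_\Omega(x)=\beta\varphi_i(x/H)+O(H^2).
\end{equation}
The number $|a_i|^{-2}\int_{-1}^1c_i$ is the area of the polygon $\{w\in\R^2\colon|\langle w,a_j\rangle|\leq1\text{ for all }j\}$, so it does not depend on $i$. Thus, $\varphi_i-\varphi_1$ has integral zero, and it is $O(k^2\varepsilon)$.

Now we remove these differences. For a function $\psi$ on $U$ and $i\neq j$, put $\eta_{ij}=h|\Delta_{ij}|/H$ and
$$\psi^\flat(u)=q^3\psi(qu),\qquad K_{ij}\psi(u')=\eta_{ij}^{-3}\int\psi(u)\,\Lambda\left(\frac{u'-\mu_{ij}u}{\eta_{ij}}\right)du.$$
By \eqref{eq:geometry}, we have $k^{-3}/4\leq\eta_{ij}\leq\delta$. So $K_{ij}\psi$ is supported in $U$, has the same integral as $\psi$, and has Lipschitz constant at most $k^{O(1)}\|\psi\|_\infty$. If $\psi$ has integral zero, then so does $\psi^\flat$, which is supported in $q^{-1}U$. Subtracting from the kernel its value at $u=0$, we get
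$$\|K_{ij}\psi^\flat\|_\infty\ll\eta_{ij}^{-4}q^{-1}\|\psi\|_\infty\ll k^{-2}\|\psi\|_\infty.$$
By the contraction principle, there are continuous functions $\psi_1,\ldots,\psi_k$ on $U$, of integral zero, such that
\begin{equation}\label{eq:system}
\psi_j+\sum_{i\neq j}K_{ij}\psi_i^\flat=\varphi_j-\varphi_1,\qquad\|\psi_j\|_\infty\ll k^2\varepsilon\qquad\text{for all } j.
\end{equation}
This equation also shows that $\psi_j$ has Lipschitz constant $k^{O(1)}$ on $U$. Define
$$r_i(x)=\psi_i(x/H)-q^3\one_{q\Z^3}(x)\,\psi_i(x/H)+\psi_i^\flat(x/H),\qquad\xi_0=\one_\Omega-\beta\sum_{i=1}^kP_ir_i.$$
Since $\beta h^{-3}\ll k^6$, we have $\|\xi_0-\one_\Omega\|_\infty\ll k\cdot k^6\cdot q^3\cdot k^2\varepsilon\ll1/k$. So $\xi_0$ satisfies the required bounds.

Because $[qx]=[x]$, the last two terms of $r_i$ cancel in $[r_i]$. By \eqref{eq:own}, this gives $\partial_iP_ir_i=[\psi_i(\cdot/H)]$. For $j\neq i$, we insert the three terms of $r_i$ in \eqref{eq:cross}. As $q\nmid\Delta_{ij}$, the set $\mathcal C_{ij}(x')\cap q\Z^3$ is a coset of $q\Delta_{ij}\Z^3$. Hence, we obtain Riemann sums for $K_{ij}\psi_i$, $-K_{ij}\psi_i$ and $K_{ij}\psi_i^\flat$ at the point $x'/H$. Their mesh is at most $qQ/H$, and each integrand is supported on a cube on which its size and Lipschitz constant are $k^{O(1)}$. Therefore,
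$$\big|X_jP_ir_i(x')-K_{ij}\psi_i^\flat(x'/H)\big|\leq k^{O(1)}/H.$$
Together with \eqref{eq:xray} and \eqref{eq:system}, this proves the lemma with $T_0=\beta[\varphi_1(\cdot/H)]$.
\end{proof}

\subsection{Correcting small errors}\label{subsec:correct}

The next lemma removes an error without creating a new one at any larger height.

\begin{lemma}\label{lem:correct}
There is an absolute constant $C_1$ such that the following holds. Let $\mathbf m$ be admissible with $m\geq k^{C_1}$, and let $Z$ be a set of matrices with $\#(Z\cap\Omega(\mathbf m))\leq m^{5/2}$. Let $D_1,\ldots,D_k$ be real cycles of the same degree with $\|D_i\|_{m_i}\leq1$. Then there is a weight $\xi$, supported on matrices of rank two in $\Omega(\mathbf m)\setminus Z$, such that
$$\partial_i\xi=D_i\quad\text{for all } i,\qquad\|\xi\|_\infty\leq k^{C_1}m^{-3}.$$
\end{lemma}

\begin{proof}
It is enough to find $\xi$ with the required support such that
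\begin{equation}\label{eq:approx}
\|\xi\|_\infty\leq k^{O(1)}m^{-3},\qquad\|\partial_i\xi-D_i\|_{m_i}\leq k^{O(1)}m^{-1/2}\quad\text{for all } i.
\end{equation}
Indeed, for large $C_1$ the errors have norm at most $1/2$. They again have equal degrees, so we can repeat the construction and sum a geometric series.

\emph{Step 1: reduction to degree zero.} A matrix $\gamma$ is determined by any two of the vectors $\gamma a_i$. So each fibre of $\gamma\mapsto\gamma a_i$ meets $\Omega(\mathbf m)$ in $O(m^3)$ matrices, whereas $\Omega(\mathbf m)$ contains $\gg(m/R)^6$ matrices of rank two. Let $\xi^*$ be the constant weight on these matrices of rank two whose sum is the common degree of the $D_i$. This degree is $O(m^3)$, so $\|\xi^*\|_\infty\leq k^{O(1)}m^{-3}$. We can therefore write $D_i-\partial_i\xi^*=[r_i]$, where $r_i$ is supported in $[-m_i,m_i]^3\setminus\{0\}$ and
$$\sum_xr_i(x)=0,\qquad\|r_i\|_\infty\leq k^{O(1)}.$$

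\emph{Step 2: moving $r_i$ to divisible vectors.} Fix a prime $t$ with $12RJ\leq t\leq24RJ$, and note that $t>Q$. Let $W=\lfloor\sqrt m\rfloor$, and let $\Theta\subset\Q/\Z$ be the set of elements of order at most $Q$, so $\#\Theta\leq Q^2$. Fix $i$. For each integer $u\in[-m_i,m_i]$, choose $W$ consecutive multiples of $t$ which are non-zero, lie in $[-m_i,m_i]$, and are within $tW$ of $u$. On these multiples $v$, put
$$\sigma_u(v)=\frac1W\sum_{\theta\in\Theta}\mathbf e(\theta(v-u)),\qquad\text{where }\mathbf e(s)=\exp(2\pi\sqrt{-1}\,s),$$
and put $\sigma_u=0$ elsewhere. This function is real and bounded by $Q^2/W$. For distinct $\theta,\theta'\in\Theta$, the number $t(\theta-\theta')$ is at distance at least $Q^{-2}$ from $\Z$. Summing geometric progressions, we get
$$\sum_v\sigma_u(v)\,\mathbf e(-\theta'(v-u))=1+O(Q^4/W)\qquad\text{for all }\theta'\in\Theta.$$
By Fourier inversion, the sum of $\one_u-\sigma_u$ over any residue class of modulus at most $Q$ is $O(Q^4/W)$. For $x\in\Z^3\cap[-m_i,m_i]^3$, put $\sigma_x(v)=\prod_{l=1}^3\sigma_{x_l}(v_l)$. Then $\sum_v|\sigma_x(v)|\leq Q^6$, and
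\begin{equation}\label{eq:classes}
\sum_{v\in\mathcal C}(\one_x-\sigma_x)(v)=O(Q^4/W)
\end{equation}
for any coset $\mathcal C$ of $\Delta\Z^3$ with $1\leq\Delta\leq Q$.

Let $s_i=\sum_xr_i(x)\sigma_x$. It is supported on non-zero vectors of $t\Z^3\cap[-m_i,m_i]^3$. Only $O(t^3W^3)$ vectors $x$ contribute to any one value of $s_i$, so $\|s_i\|_\infty\leq k^{O(1)}$. By \eqref{eq:classes} with $\Delta=1$, we also have $|\sum_vs_i(v)|\leq k^{O(1)}m^{5/2}$.

Now apply \eqref{eq:cross} to $\one_x-\sigma_x$. On the support of this function, the factor $\Lambda$ varies by $O(tW/h)$. Hence, for $j\neq i$, \eqref{eq:classes} gives
$$\|X_jP_i(\one_x-\sigma_x)\|_\infty\ll h^{-3}\left(\frac{Q^4}{W}+\frac{Q^6tW}{h}\right)\leq k^{O(1)}m^{-7/2}.$$
Summing over $x$, we obtain
\begin{equation}\label{eq:high}
\partial_iP_i(r_i-s_i)=[r_i]-[s_i],\qquad\|\partial_jP_i(r_i-s_i)\|_{m_j}\leq k^{O(1)}m^{-1/2}\quad\text{for } j\neq i.
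\end{equation}

\emph{Step 3: removing $s_i$.} The cycle $[s_i]$ is supported on points of height at most $m_i/t$, so there is room for the weights $G_i$. Put
$$\xi_i=h^{-3}\sum_{x\neq0}\ \sum_{y\in\{1,\ldots,h\}^3}s_i(tx)\,G_i(x,y).$$
All the matrices which occur satisfy $|\gamma a_j|\leq2RJm_i/t+Qh\leq m$ for every $j$, so they lie in $\Omega(\mathbf m)$. Each matrix occurs for at most $\#S_i$ triples $(p,x,y)$, so $\|\xi_i\|_\infty\leq k^{O(1)}m^{-3}$. By \eqref{eq:gadget},
\begin{equation}\label{eq:low}
\partial_i\xi_i=[s_i],\qquad\|\partial_j\xi_i\|_{m_j}\leq h^{-3}\Big|\sum_vs_i(v)\Big|\leq k^{O(1)}m^{-1/2}\quad\text{for } j\neq i.
\end{equation}

By \eqref{eq:own}, \eqref{eq:high} and \eqref{eq:low}, the weight $\xi^*+\sum_i\big(P_i(r_i-s_i)+\xi_i\big)$ satisfies \eqref{eq:approx}. Finally, we set it to zero on $Z$ and on the matrices of rank less than two. For $x\neq0$, only $O(m)$ matrices of rank one in $\Omega(\mathbf m)$ satisfy $\gamma a_j=x$. So the value of $X_j$ at $x$ changes by at most $k^{O(1)}m^{-3}(m^{5/2}+m)$, and \eqref{eq:approx} still holds.
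\end{proof}

\subsection{Our construction}\label{subsec:rounding}

We need the following variant of the Beck--Fiala theorem \cite{BF}.

\begin{lemma}\label{lem:rounding}
Let $E$ be a finite set and $w\colon E\to[0,1]$. Let $\mathcal H$ be a family of disjoint subsets of $E$, on each of which the sum of $w$ is an integer. Let $\mathcal S$ be a family of subsets of $E$ such that each element lies in at most $k$ of them. Then there is $w'\colon E\to\{0,1\}$ which has the same sum as $w$ on each set of $\mathcal H$, and whose sum on each set of $\mathcal S$ differs from that of $w$ by at most $2k$.
\end{lemma}

\begin{proof}
Suppose that $w$ has $f>0$ non-integral values. A set of $\mathcal H$ containing one of them contains at least two, so there are at most $f/2$ such sets. Fewer than $f/2$ sets of $\mathcal S$ contain more than $2k$ of them. Hence, we can move the non-integral values along a line, keeping the sums over all these sets fixed, until one more value becomes $0$ or $1$. We repeat this until $f=0$. The sum over a set of $\mathcal S$ starts to change only when at most $2k$ of its values can still move.
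\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Let $N=k^{C_2}$, where $C_2$ is a sufficiently large absolute constant. None of the implied constants below depends on $C_2$. Put
$$H=N^2,\qquad\alpha=\frac1{4H},\qquad\Omega=\Omega(H,\ldots,H).$$
By a \emph{class} we mean a proportionality class of integer matrices of rank two which meets $\Omega$. There are at most $(2H+1)^6$ classes, and this is at most a fixed power of $k$. For a class $\mathfrak c$, put $\omega(\mathfrak c)=\#(\mathfrak c\cap\Omega)\leq2H$. The points $[\gamma a_i]$ depend only on the class of $\gamma$, so $\partial_i$ is defined for functions on classes. A weight on the matrices of rank two in $\Omega$ gives such a function, with the same $\partial_i$, by summing over each class. Our goal is a function on classes with values in $\{0,1\}$ and with the cycles required in the theorem.

\emph{Step 1: reserving switches.} Let $Y=\lfloor N^{7/4}\rfloor$. For each $i$ and each point $[x]\neq[e_1]$ of height at most $2N$, with $x$ primitive, we choose $10k$ weights of the form
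$$\Sigma=G_i(x,y)-G_i(e_1,y),\qquad y\in\Z^3\cap[Y,2Y]^3,$$
and call them \emph{switches}. By \eqref{eq:gadget},
\begin{equation}\label{eq:switch}
\partial_i\Sigma=[x]-[e_1],\qquad\partial_j\Sigma=0\quad\text{for } j\neq i.
\end{equation}
Altogether, the switches involve at most $k^{O(1)}N^3$ matrices. We choose the vectors $y$ one at a time so that all these matrices have rank two and are pairwise non-proportional. Within one switch, this holds as soon as $y$ is not in the plane spanned by $x$ and $e_1$, which excludes at most $(Y+1)^2$ values. The vector $\gamma_{p,x,y}a_i$ is non-zero and independent of $y$, so $\gamma_{p,x,y}$ is proportional to a given earlier matrix for at most one $y$, and the same is true of $\gamma_{p,e_1,y}$. This excludes at most $k^{O(1)}N^3$ further values, so a choice is always possible.

These matrices lie in $\Omega$, and satisfy $|\gamma a_j|\geq Y/2$ for $j\neq i$. The greatest common divisor of the entries of such a matrix divides $\langle p,a_i\rangle$. So every matrix in its class satisfies $|\gamma a_j|\geq Y/(4RJ)\geq2N^{3/2}$. We call these classes \emph{reserved}, and denote their union by $Z$. If $\mathbf m$ is admissible and $Z$ meets $\Omega(\mathbf m)$, then $m\geq N^{3/2}$ and
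$$\#(Z\cap\Omega(\mathbf m))\leq k^{O(1)}N^3\cdot mN^{-3/2}\leq k^{O(1)}m^2\leq m^{5/2}.$$
Thus, Lemma~\ref{lem:correct} applies with this set $Z$ whenever $m\geq N$.

\emph{Step 2: an exact real solution.} Take $\xi_0$ and $T_0$ from Lemma~\ref{lem:positive}, and let $T$ be obtained by rounding down the coefficients of $T_0$. We define a function $w$ on classes. If $\mathfrak c$ is not reserved, we put $w(\mathfrak c)=\alpha\sum_{\gamma\in\mathfrak c}\xi_0(\gamma)$. For each pair $(i,[x])$, on $5k$ of its switches $\Sigma$ we let $w$ be the indicator function of the classes where $\Sigma=-1$. On the other $5k$, we let it be the indicator function of the classes where $\Sigma=1$. So we will be able to add the former switches and to subtract the latter ones, keeping these values in $\{0,1\}$.

Compared with $\alpha\xi_0$, we have dropped the matrices of rank less than two, of which there are $O(H)$ in each non-zero fibre, and changed $k^{O(1)}N^3$ values by at most $1$. Hence, $\|\partial_iw-T\|_H\leq k^{O(1)}N^3$ for all $i$. By Lemma~\ref{lem:correct}, after adding a weight of size at most $k^{O(1)}N^3H^{-3}=k^{O(1)}N^{-3}$ which vanishes on $Z$, we have
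\begin{equation}\label{eq:exact}
\partial_iw=T\qquad\text{for all } i.
\end{equation}

\emph{Step 3: rounding from the top.} We now shrink an admissible tuple $\mathbf m$, starting from $(H,\ldots,H)$. Call a class \emph{active} if it meets $\Omega(\mathbf m)$ and is not reserved. We maintain \eqref{eq:exact}, together with the conditions that $w\in[0,1]$ on the active classes and $w\in\{0,1\}$ on all the others.

As long as some $m_i$ exceeds $2N$, choose $i$ with $m_i$ maximal, and let $\mathbf m'$ be obtained by replacing $m_i$ by $(1-\delta)m_i$. This tuple is admissible, and its entries are at least $N$. Let $E$ be the set of classes which are active for $\mathbf m$ but not for $\mathbf m'$. For an index $j$ and a point $P$, let $E_{j,P}$ be the set of classes in $E$ with $[\gamma a_j]=P$. If the height of $P$ exceeds $m_i'$, then no class with $[\gamma a_i]=P$ remains active. Since $T$ has integer coefficients, \eqref{eq:exact} shows that the sum of $w$ over $E_{i,P}$ is an integer.

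We apply Lemma~\ref{lem:rounding} on $E$, taking for $\mathcal H$ these disjoint sets $E_{i,P}$ and for $\mathcal S$ all the sets $E_{j,P}$. For each $j$, including $j=i$, this changes $\partial_jw$ by a cycle supported on points of height at most $m_j'$, with coefficients bounded by $2k$. These $k$ cycles have the same degree. By Lemma~\ref{lem:correct} for $\mathbf m'$, we restore \eqref{eq:exact} by adding a weight of size at most $k^{O(1)}N^{-3}$, which affects only the classes that remain active.

It remains to check that $w$ stays in $[0,1]$. There are $O(k^3\log N)$ steps, so the sizes of all the correcting weights, including the one from Step~2, add up to at most $k^{O(1)}N^{-3}\log N\leq\alpha/4$. Hence, as long as $\mathfrak c$ is active,
$$0<\tfrac12\alpha\,\omega(\mathfrak c)\leq w(\mathfrak c)\leq\tfrac32\alpha\,\omega(\mathfrak c)\leq\tfrac34.$$

\emph{Step 4: using the switches.} When all the $m_i$ are at most $2N$, we round the remaining active classes by Lemma~\ref{lem:rounding}, with $\mathcal H$ empty. Now $w$ takes only the values $0$ and $1$, and $\partial_jw=T+D_j$. The $D_j$ are integer cycles of the same degree, supported on points of height at most $2N$, with coefficients bounded by $2k$. The values of $w$ on the reserved classes are still those from Step~2.

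Fix the index $i$ from the statement of the theorem. Put $F_i=D_1-D_i+[e_1]-[e_2]$, and $F_j=D_1-D_j$ for $j\neq i$. Each $F_j$ has degree zero, so it is a combination of the cycles $[x]-[e_1]$, where $[x]\neq[e_1]$ has height at most $2N$, with integer coefficients bounded by $4k+1\leq5k$. By \eqref{eq:switch}, adding or subtracting the corresponding numbers of switches changes each $\partial_jw$ by exactly $F_j$, and $w$ still takes values in $\{0,1\}$. Let $\Gamma_i$ consist of one matrix from each class with $w=1$. It has the required property with $T_i=T+D_1$.
\end{proof}

\section{A further question}\label{sec:question}

Our constant $c$ is effective but very small, and we have not tried to optimise it. Theorem~\ref{thm:class} does not give unbounded $n$-rank in any fixed degree, and Theorem~\ref{thm:periodic} is only a lower bound for the order of growth considered in \cite{DH}. It is natural to ask if the gain can be linear.

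\begin{question}
Do Theorems~\ref{thm:class} and~\ref{thm:periodic} remain true with $cd$ in place of $d^c$, for some absolute constant $c>0$?
\end{question}

\end{document}
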